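\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Wr}{Wr}
\newcommand{\kk}{\Bbbk}
\newcommand{\ot}{\otimes}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sy}{\mathrm{S}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\Ff}{\mathfrak{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Pc}{\mathcal{P}}

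\begin{document}

\title{Adjoint algebra and polynomial identities of the Witt algebra $W_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the polynomial identities of the Lie algebra $W_1$ of vector fields on the line over a field of characteristic zero. Our main result is that all of them follow from the standard Lie identity of degree $5$. The proof rests on a theorem of Poincar\'e--Birkhoff--Witt type for the algebra generated by the adjoint operators of generic vector fields. As an application, we show that the identities of the natural representation of $W_1$ follow from the standard identity of degree $3$. Finally, we construct a $9$-dimensional Lie algebra which satisfies all identities of $W_1$, but does not embed into any Lie algebra of special derivations.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The {\em Witt algebra} $W_1=\kk[t]\frac{d}{dt}$ over a field $\kk$ of characteristic zero is the first of Cartan's simple infinite-dimensional Lie algebras. It is well known to satisfy the {\em standard Lie identity of degree $5$},
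\begin{equation}\label{st5}
\sum_{\sigma\in\mathfrak{S}_4}\sgn\sigma\,
[x_{\sigma(1)},[x_{\sigma(2)},[x_{\sigma(3)},[x_{\sigma(4)},x_5]]]]=0.
\end{equation}
The free algebras of the variety generated by $W_1$ were investigated by Kirillov, Kontsevich and Molev \cite{KKM}, and Molev \cite{Mol} determined their multilinear components as modules for the symmetric group. A basis of the $\mathbb{Z}$-graded identities of $W_1$ was found by Freitas, Koshlukov and Krasilnikov \cite{FrKK}. More recently, Feigin, Kanel-Belov and Khoroshkin \cite{FeKK} derived a commutative analogue of the Specht property from the Noetherianity of tensor modules, and standard identities were applied to ideals in the enveloping algebras of the Witt and Virasoro algebras; see \cite{PT,Std}.

In this paper, we consider the long-standing question of whether every polynomial identity of $W_1$ is a consequence of \eqref{st5}; see, e.g., \cite{Raz2,FrKK}. The closest results known to us are due to Razmyslov \cite{Raz1} and to Pogudin and Razmyslov \cite{PR}. They show that a simple, respectively semiprime, Lie algebra satisfying \eqref{st5} embeds into the Lie algebra $A\partial$ of {\em special derivations} of a commutative algebra $A$ with a derivation $\partial$. Such an algebra therefore satisfies all identities of $W_1$. To our knowledge, even the existence of a finite basis for the identities of $W_1$ has remained open. Our main result, Theorem \ref{main}, answers the question in the affirmative: {\em the identity \eqref{st5} is a basis of the polynomial identities of $W_1$.}

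The strategy resembles that in the work of Bagnoli and Ko\v{z}i\'c on the double Yangian and its reflection subalgebras \cite[Thm. 2.6, Sect. 3.2]{BK}. There, the proposed relations are used to reduce elements of an associated graded algebra, and the remaining top degree components are separated by evaluating them at several independent points. The latter argument goes back to Etingof and Kazhdan \cite{EK} and Nazarov \cite{Naz}. In our setting, the evaluation $x\ot t^r\mapsto u^r x$ of a loop algebra is replaced by the substitution $x^{(r)}\mapsto u^r$ in a differential polynomial, which is the classical symbolic method; cf. \cite{KKM,Mol}. In Section \ref{sec2}, evaluation at one point yields a theorem of Poincar\'e--Birkhoff--Witt type for the {\em adjoint algebra} of generic vector fields. Evaluation at two points then controls the identities which are skew-symmetric in two variables. This is enough, since no nonzero multilinear Lie polynomial of degree greater than $1$ is symmetric in all its variables.

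In Section \ref{sec3}, we prove the main theorem and deduce that the identities of the representation of $W_1$ on $\kk[t]$ follow from the standard associative identity of degree $3$. We then turn to the embedding problem discussed in \cite{PR}, which asks whether every Lie algebra satisfying \eqref{st5} embeds into a Lie algebra of special derivations. By the main theorem, this is true for the free algebras of the variety defined by \eqref{st5}. We show that it fails in general, by giving a counterexample of dimension $9$.

\section{Adjoint algebra for the Witt algebra \texorpdfstring{$W_1$}{W1}}\label{sec2}

In this section, we introduce the Lie algebra of generic vector fields and find the relations among the products of its elements. Next, we determine the graded algebra associated with its adjoint algebra. Finally, we describe the kernel of the evaluation at two points.

\subsection{Generic vector fields}\label{sub21}

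All algebras are over a field $\kk$ of characteristic zero. Denote the standard associative polynomials by
$$
s_k(X_1,\ldots,X_k)=\sum_{\sigma\in\mathfrak{S}_k}\sgn\sigma\, X_{\sigma(1)}\ldots X_{\sigma(k)}.
$$
For elements $f,g,h$ of a Lie algebra $L$ put
\begin{align}
w(f,g,h)&=s_3(\ad f,\ad g,\ad h)=\cyc \ad[f,g]\,\ad h,\label{w}\\
p(f,g,h)&=\cyc f\cdot[g,h]\in\Sy^2(L).\label{p}
\end{align}
Here and below, $\cyc$ is the sum over the three cyclic permutations of $f,g,h$, and the dot stands for the product in the symmetric algebra $\Sy(L)$.

By a {\em differential algebra} we mean a commutative associative algebra $A$ with a derivation $\partial\colon a\mapsto a'$. Let $\W(A)$ be the Lie algebra obtained by equipping $A$ with the bracket
$$
[f,g]=fg'-f'g .
$$
Thus $W_1=\W(\kk[t])$. We write $\Wr(f,g,h)$ for the Wronskian, i.e. the determinant with the rows $(f,g,h)$, $(f',g',h')$ and $(f'',g'',h'')$. The following facts are well known. In particular, the role of the operators \eqref{w} was recognized by Razmyslov \cite{Raz1}.

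\begin{lem}\label{basic}
The Lie algebra $\W(A)$ satisfies \eqref{st5}. Moreover, for all $e,f,g,h\in A$ we have
\begin{gather}
\cyc f[g,h]=0,\qquad w(f,g,h)\,e=-2\Wr(f,g,h)\,e,\label{basic1}\\
\cyc\left(f''[g,h]+f[g,h]''\right)=2\Wr(f,g,h).\label{basic2}
\end{gather}
\end{lem}

\begin{proof}
Suppose that a multilinear differential polynomial is alternating in $r$ of its variables. In each of its monomials these variables carry derivatives of distinct orders, hence at least $r(r-1)/2$ derivatives in total. The monomials in \eqref{st5} contain four derivatives and those in $\cyc f[g,h]$ contain one, so both expressions vanish. The monomials in $w(f,g,h)e$ and in the left-hand side of \eqref{basic2} contain exactly three derivatives. Hence these expressions are scalar multiples of $\Wr(f,g,h)e$ and $\Wr(f,g,h)$, respectively. For $(f,g,h,e)=(1,t,t^2,1)$ they equal $-4$ and $4$, while the Wronskian equals $2$.
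\end{proof}

Fix a countably infinite set of variables $Z$ and let $\Ff$ be the free Lie algebra on $Z$. Let
$$
D=\kk[\,z^{(r)}\,:\,z\in Z,\ r\geqslant 0\,]
$$
be the algebra of differential polynomials. The {\em Lie algebra of generic vector fields} $\Lf$ is the subalgebra of $\W(D)$ generated by $Z$. A differential polynomial which vanishes on $\kk[t]$ is zero, since finitely many derivatives of a polynomial at $t=0$ can be prescribed arbitrarily. Hence the kernel of the epimorphism $\Ff\to\Lf$ consists precisely of the identities of $W_1$.

If a differential polynomial is linear in a variable $x$, we define its {\em evaluation at $u$} by the substitution $x^{(r)}\mapsto u^r$ for all $r\geqslant 0$, where $u$ is an indeterminate. If it is linear in each of two variables $x$ and $y$, its {\em evaluation at $(u,v)$} is defined by $x^{(r)}y^{(s)}\mapsto u^rv^s$.

\subsection{Products of generic vector fields}\label{sub22}

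Let $\Pc=\bigoplus_{k\geqslant 0}\Pc_k$ be the quotient of the algebra $\Sy(\Lf)=\bigoplus_{k\geqslant 0}\Sy^k(\Lf)$ by the ideal generated by all $p(f,g,h)$ with $f,g,h\in\Lf$. By \eqref{basic1}, multiplication in $D$ gives linear maps
$$
\pi_k\colon\Pc_k\to D,\qquad f_1\cdot\ldots\cdot f_k\mapsto f_1\ldots f_k .
$$
Relations of the same form as \eqref{p} and \eqref{p4} also occur in the theory of transposed Poisson algebras; cf. \cite{BBGW}.

\begin{lem}\label{lemp4}
For all $e,f,g,h\in\Lf$ the following relation holds in $\Pc$:
\begin{equation}\label{p4}
\cyc f\cdot[[g,h],e]=0 .
\end{equation}
\end{lem}

\begin{proof}
Denote the left-hand side by $\Sigma_1$ and put $\Sigma_2=\cyc[f,e]\cdot[g,h]$. By the Jacobi identity, in $\Sy^2(\Lf)$ we have
$$
\Sigma_1-\Sigma_2=\cyc p(f,[g,h],e).
$$
Applying the derivation $[\,\cdot\,,e]$ to $p(f,g,h)$ we get
$$
\Sigma_1+\Sigma_2=p([f,e],g,h)+p(f,[g,e],h)+p(f,g,[h,e]).
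$$
Thus $2\Sigma_1=0$ in $\Pc$.
\end{proof}

\begin{pro}\label{products}
The map $\pi_k$ is injective for every $k\geqslant 0$.
\end{pro}

\begin{proof}
The kernel of $\pi_k$ is stable under linear substitutions of the variables. By linearization, it suffices to consider the components $\Pc_k(X)$ which are multilinear in a finite set $X\subset Z$. We use induction on $|X|$, for all $k$ simultaneously. There is nothing to prove if $X$ is empty or $k\leqslant 1$. Let $k\geqslant 2$, choose $z\in X$ and put $X_0=X\setminus\{z\}$.

For $j\geqslant 0$ and $r=k+j-1$ consider the elements
\begin{equation}\label{gamma}
\gamma_j(f_1,\ldots,f_r)=f_1\cdot\ldots\cdot f_{k-1}\cdot\big((\ad f_k\ldots\ad f_r)\,z\big),
\end{equation}
where $f_1,\ldots,f_r\in\Lf$ are jointly multilinear in $X_0$. Let $G_j$ be the span of the values of $\gamma_0,\ldots,\gamma_j$ and let $G_{-1}=0$. The union of the subspaces $G_j$ is $\Pc_k(X)$.

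Modulo $G_{j-1}$, the element \eqref{gamma} is symmetric in $f_1,\ldots,f_r$. This is clear for the first $k-1$ arguments. For the last $j$ arguments it follows from $[\ad f,\ad g]=\ad[f,g]$. If $j\geqslant 1$, then $f_{k-1}$ and $f_k$ can be interchanged by means of the relation
$$
f\cdot[g,e]-g\cdot[f,e]=-[f,g]\cdot e,
$$
which is $p(f,g,e)=0$. Thus $\gamma_j$ induces a surjection onto $G_j/G_{j-1}$ from the component of $\Sy^r(\Lf)$ which is multilinear in $X_0$.

This surjection annihilates the multiples of $p(f,g,h)$. Indeed, let us take the two factors of each term of $p(f,g,h)$ as the first two arguments of $\gamma_j$. If $k\geqslant 3$, the result is a multiple of $p(f,g,h)$. If $k=2$, the result has the form \eqref{p4}. Hence we obtain a surjection $\Pc_r(X_0)\to G_j/G_{j-1}$.

Now apply $\pi_k$ and evaluate the variable $z$ at $u$. The elements of $G_j$ become polynomials in $u$ of degree at most $j$, and for the element \eqref{gamma} the coefficient of $u^j$ is $f_1\ldots f_r$. Taking this coefficient defines the second map in
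$$
\Pc_r(X_0)\to G_j/G_{j-1}\to D ,
$$
and the composition is $\pi_r$. It is injective by the induction hypothesis. As the first map is surjective, the second one is injective. This holds for all $j$, so $\pi_k$ is injective on $\Pc_k(X)$.
\end{proof}

\subsection{Poincar\'e--Birkhoff--Witt Theorem for the adjoint algebra}\label{sub23}

Let $D[\partial]$ be the algebra of differential operators with coefficients in $D$. The {\em adjoint algebra} $\Ec$ is its unital subalgebra generated by the operators
$$
\ad f=f\partial-f',\qquad f\in\Lf .
$$
Let $C\subset D$ be the span of $1$ and all $\Wr(f,g,h)$ with $f,g,h\in\Lf$. We identify the elements of $D$ with operators of order $0$. Then $C\subset\Ec$ by \eqref{basic1}.

\begin{lem}\label{lemC}
The space $C$ is a subalgebra of $D$. For all $c\in C$ and $e\in\Lf$ we have $ce\in\Lf$, $ec'\in C$ and
\begin{equation}\label{cad}
c\,\ad e=\ad(ce)+ec' .
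\end{equation}
\end{lem}

\begin{proof}
The algebra $\Ec$ preserves $\Lf$, so $ce\in\Lf$. Next, $ec'=[\ad e,c]$, and this belongs to $C$ because
$$
[\ad e,w(f,g,h)]=w([e,f],g,h)+w(f,[e,g],h)+w(f,g,[e,h]).
$$
Formula \eqref{cad} is immediate from $\ad e=e\partial-e'$. Finally, replacing $f$ by $cf$ multiplies the column $(f,f',f'')^{\mathrm{T}}$ by a triangular matrix which depends only on $c$ and has trace $3c$. Therefore
$$
3c\Wr(f,g,h)=\Wr(cf,g,h)+\Wr(f,cg,h)+\Wr(f,g,ch)\in C
$$
for all $f,g,h\in\Lf$.
\end{proof}

Equip $\Ec$ with the ascending filtration by the order of differential operators. Taking the top degree component of the evaluation of $Ex$ at $u$, i.e. the principal symbol of $E\in\Ec$, we identify the graded algebra $\Ac=\gr\Ec$ with a subalgebra of $D[u]$. In particular, $\Ac$ is commutative. For $f\in\Lf$ we write $\bar f=fu\in\Ac_1$ for the symbol of $\ad f$.

\begin{thm}\label{pbw}
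We have $\Ac_0=C$. For every $k\geqslant 1$ the assignment $f_1\cdot\ldots\cdot f_k\mapsto\bar f_1\ldots\bar f_k$ defines an isomorphism of vector spaces $\Pc_k\to\Ac_k$.
\end{thm}

\begin{proof}
Let $\Fc_k$ be the span of $C$ and all products of at most $k$ operators $\ad f$ with $f\in\Lf$. The union of these spaces is $\Ec$, and the elements of $\Fc_k$ have order at most $k$. By Lemma \ref{lemC} and induction on $k$, we have $C\Fc_k\subset\Fc_k$.

For $k\geqslant 1$ the products $\ad f_1\ldots\ad f_k$ define a surjection $\Sy^k(\Lf)\to\Fc_k/\Fc_{k-1}$. By \eqref{w}, it takes a multiple of $p(f,g,h)$ to the class of an element of $w(f,g,h)\Fc_{k-2}\subset\Fc_{k-2}$, i.e. to zero. Hence we have maps
$$
\Pc_k\to\Fc_k/\Fc_{k-1}\to D ,
$$
where the first one is surjective and the second one takes the coefficient of $\partial^k$. Their composition is $\pi_k$, so both are injective by Proposition \ref{products}. Thus an element of $\Fc_k$ of order less than $k$ belongs to $\Fc_{k-1}$. Consequently, $\Fc_k$ consists of all elements of $\Ec$ of order at most $k$, and the theorem follows.
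\end{proof}

\subsection{Evaluation at two points}\label{sub24}

Filter the algebra $\Ec\ot\Ec$ by total order, so that its graded algebra is $\Ac\ot\Ac$. On both algebras, let $\tau$ be the automorphism which interchanges the tensor factors. For an element $a$ of $\Ec$ or $\Ac$ put
$$
a^{\pm}=a\ot 1\pm 1\ot a .
$$
Consider the algebra homomorphism
$$
\mu\colon\Ac\ot\Ac\to D[u,v],\qquad a(u)\ot b(u)\mapsto a(u)\,b(v).
$$

\begin{lem}\label{kermu}
The ideal $\ker\mu$ is generated by the elements
\begin{equation}\label{gens}
c^-,\qquad q(f,g)=\bar f\ot\bar g-\bar g\ot\bar f,\qquad
\bar p(f,g,h)=\cyc\bar h\ot\overline{[f,g]},
\end{equation}
where $c\in C$ and $f,g,h\in\Lf$.
\end{lem}

\begin{proof}
Let $\Kc$ be the ideal generated by \eqref{gens}. By \eqref{basic1}, it is contained in $\ker\mu$. Both ideals are bigraded, so it suffices to compare them in each $\Ac_k\ot\Ac_l$.

Modulo the elements $c^-$, every element of $\Ac_0\ot\Ac_l$ is congruent to one of $1\ot\Ac_l$, and $\mu$ is injective on the latter space. The same argument applies to $\Ac_k\ot\Ac_0$. Let $k,l\geqslant 1$. By Theorem \ref{pbw}, the space $\Ac_k\ot\Ac_l$ is spanned by the elements
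$$
\bar f_1\ldots\bar f_k\ot\bar f_{k+1}\ldots\bar f_{k+l}.
$$
Modulo the elements $q(f,g)$, these are symmetric in $f_1,\ldots,f_{k+l}$. Thus $\Sy^{k+l}(\Lf)$ maps onto the component of bidegree $(k,l)$ of $(\Ac\ot\Ac)/\Kc$. Since $\bar p(f,g,h)\in\Kc$, this map factors through $\Pc_{k+l}$. Its composition with $\mu$ is $u^kv^l\pi_{k+l}$, which is injective by Proposition \ref{products}. Hence $\mu$ is injective on this component as well.
\end{proof}

The elements $c^-$ and $q(f,g)$ change sign under $\tau$. The next proposition shows that only certain multiples of them are needed to obtain the $\tau$-invariant part of the kernel.

\begin{pro}\label{invariant}
Let $\Ic$ be a $\tau$-stable ideal of $\Ac\ot\Ac$ which contains the elements
\begin{equation}\label{four}
\bar p(f,g,h),\qquad q(f,g)\,\bar h^-,\qquad c^-\,\bar h^-,\qquad c^-d^-
\end{equation}
for all $f,g,h\in\Lf$ and $c,d\in C$. Then $\Ic$ contains every $\tau$-invariant element of $\ker\mu$.
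\end{pro}

\begin{proof}
Let $\mathcal{N}$ be the ideal generated by all $d^-$ and $\bar h^-$. By Theorem \ref{pbw}, the algebra $\Ac$ is generated by the elements $d\in C$ and $\bar h$. Hence $\tau$ acts trivially modulo $\mathcal{N}$, i.e. we have $\alpha-\tau\alpha\in\mathcal{N}$ for all $\alpha\in\Ac\ot\Ac$. By assumption, $c^-\mathcal{N}\subset\Ic$. The equality
$$
q(f,g)=\bar f^-\,(1\ot\bar g)-\bar g^-\,(1\ot\bar f)
$$
shows that $q(f,g)\,d^-\in\Ic$, so that $q(f,g)\,\mathcal{N}\subset\Ic$ too.

Let $\xi\in\ker\mu$ be $\tau$-invariant. By Lemma \ref{kermu}, we have $\xi\equiv\sum_i\kappa_i\alpha_i$ modulo $\Ic$, where $\alpha_i\in\Ac\ot\Ac$ and each $\kappa_i$ is of the form $c^-$ or $q(f,g)$. As $\tau\kappa_i=-\kappa_i$, we obtain
$$
2\xi=\xi+\tau\xi\equiv\sum_i\kappa_i\,(\alpha_i-\tau\alpha_i)\equiv 0\pmod{\Ic},
$$
which proves the proposition.
\end{proof}

\section{Polynomial identities of the Witt algebra \texorpdfstring{$W_1$}{W1}}\label{sec3}

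In this section, we show that the elements \eqref{four} are top degree components of consequences of the standard identity, and we derive the main theorem from this. We then apply it to the natural representation of $W_1$ and discuss the embedding problem.

\subsection{Consequences of the standard identity}\label{sub31}

Formula \eqref{half} below says that $w(f,g,h)$ is a $\frac12$-derivation. This property is known; cf. \cite{Raz1,Fil}. We include its short proof.

\begin{lem}\label{conseq}
Let $L$ be a Lie algebra satisfying \eqref{st5} and let $f,g,h,x,y\in L$. Put $F=\ad f$, $G=\ad g$, $H=\ad h$ and $w=w(f,g,h)$. Then
\begin{gather}
[wx,y]+2\cyc\big[Hx,[F,G]y\big]=0,\label{c1}\\
w[x,y]=\tfrac12\big([wx,y]+[x,wy]\big)\label{half}
\end{gather}
and
\begin{equation}\label{c3}
\begin{split}
&[Fx,HGy]-[HFx,Gy]+[HGx,Fy]-[Gx,HFy]\\
&\qquad=\big([F,G]H+[[F,G],H]\big)[x,y].
\end{split}
\end{equation}
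\end{lem}

\begin{proof}
Identity \eqref{st5} says that $s_4$ vanishes on adjoint operators. Writing $P\circ Q=PQ+QP$, we have
$$
s_4(X_1,X_2,X_3,X_4)=[X_1,X_2]\circ[X_3,X_4]-[X_1,X_3]\circ[X_2,X_4]+[X_1,X_4]\circ[X_2,X_3].
$$
Therefore
$$
0=s_4(F,G,H,\ad x)\,y=\cyc\Big([F,G][Hx,y]+\big[Hx,[F,G]y\big]\Big).
$$
Since $[F,G]$ is a derivation, this is \eqref{c1}. Next, by \eqref{w} and the Leibniz rule,
$$
w[x,y]=[wx,y]+[x,wy]+\cyc\big[Hx,[F,G]y\big]+\cyc\big[[F,G]x,Hy\big].
$$
By \eqref{c1}, and the same formula with $x$ and $y$ interchanged, the two sums equal $-\frac12[wx,y]$ and $-\frac12[x,wy]$. This proves \eqref{half}.

Finally, the three terms of $s_4(F,G,\ad x,\ad y)\,h=0$ are
\begin{align*}
\big([F,G]\circ\ad[x,y]\big)h&=-\big([F,G]H+[[F,G],H]\big)[x,y],\\
-\big(\ad(Fx)\circ\ad(Gy)\big)h&=[Fx,HGy]-[HFx,Gy],\\
\big(\ad(Fy)\circ\ad(Gx)\big)h&=[HGx,Fy]-[Gx,HFy].
\end{align*}
Adding them we get \eqref{c3}.
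\end{proof}

Let $L$ be a Lie algebra equipped with a homomorphism $\varphi\colon\Lf\to L$. We say that $L$ is {\em admissible} if it satisfies \eqref{st5} and the assignments $\ad f\mapsto\ad\varphi(f)$ define a representation of $\Ec$ on $L$. For example, let $\widetilde{D}\supset D$ be the algebra of differential polynomials in $Z$ and two new variables $x$ and $y$. Then $\W(\widetilde{D})$ is admissible by Lemma \ref{basic}.

For an admissible algebra $L$ and an element $\theta=\sum_iE_i\ot\widetilde{E}_i$ of $\Ec\ot\Ec$, define a bilinear operation on $L$ by
$$
\langle\theta\rangle(x,y)=\sum_i\,[E_i\,x,\widetilde{E}_i\,y].
$$
For all $E,\widetilde{E}\in\Ec$, $f\in\Lf$ and $c\in C$ we have
\begin{gather}
\langle\theta\rangle(Ex,\widetilde{E}y)=\langle\theta\,(E\ot\widetilde{E})\rangle(x,y),\qquad
\langle\theta\rangle(y,x)=-\langle\tau\theta\rangle(x,y),\label{right}\\
(\ad f)\,\langle\theta\rangle(x,y)=\langle(\ad f)^+\theta\rangle(x,y),\qquad
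c\,\langle\theta\rangle(x,y)=\tfrac12\langle c^+\theta\rangle(x,y).\label{left}
\end{gather}
The last equality follows from \eqref{half}, because $C$ is spanned by $1$ and the operators $w(f,g,h)$.

\begin{pro}\label{key}
Let $\theta\in\Ec\ot\Ec$ be $\tau$-invariant. If the operation $\langle\theta\rangle$ vanishes on $\W(\widetilde{D})$, then it vanishes on every admissible algebra.
\end{pro}

\begin{proof}
Let $\Jc$ be the set of all $\eta\in\Ec\ot\Ec$ such that $\langle\eta\rangle$ vanishes on every admissible algebra. By \eqref{right}, it is a $\tau$-stable right ideal. Hence $\gr\Jc$ is a $\tau$-stable ideal of the commutative algebra $\Ac\ot\Ac$. Let us show that it contains the elements \eqref{four}.

By \eqref{c1}, we have
$$
w(f,g,h)\ot 1+2\cyc\ad h\ot\ad[f,g]\in\Jc .
$$
As $w(f,g,h)$ has order $0$, the image of this element in degree $2$ is $2\bar p(f,g,h)$. Next, by \eqref{left}, the right-hand side of \eqref{c3} is given by an element of $\Ec\ot\Ec$ of total order at most $2$. Thus \eqref{c3} provides an element of $\Jc$ whose image in degree $3$ is
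$$
\bar f\ot\bar h\bar g-\bar h\bar f\ot\bar g+\bar h\bar g\ot\bar f-\bar g\ot\bar h\bar f
=-q(f,g)\,\bar h^- .
$$
To get the remaining elements, apply the equalities $c\,\ad h=\ad(ch)+hc'$ and $c\,d=(cd)$ in $\Ec$ to a bracket $[x,y]$. By Lemma \ref{lemC} and \eqref{left}, this gives
$$
\tfrac12\,c^+(\ad h)^+-(\ad(ch))^+-\tfrac12\,(hc')^+\in\Jc
\qquad\text{and}\qquad
\tfrac14\,c^+d^+-\tfrac12\,(cd)^+\in\Jc .
$$
Since $a^+b^++a^-b^-=2(ab)^+$ for all $a,b\in\Ac$, the images of these elements in degrees $1$ and $0$ are $-\frac12c^-\bar h^-$ and $-\frac14c^-d^-$, respectively. By Proposition \ref{invariant}, we conclude that $\gr\Jc$ contains all $\tau$-invariant elements of $\ker\mu$.

We now prove that $\theta\in\Jc$ by induction on its total order $k$. Let $\bar\theta$ be the image of $\theta$ in the component of degree $k$ of $\Ac\ot\Ac$. For $a,b\in D$, the evaluation of $[a\,x^{(r)},b\,y^{(s)}]$ at $(u,v)$ is
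$$
(v-u)\,ab\,u^rv^s+[a,b]\,u^rv^s .
$$
Hence the component of degree $k+1$ in the evaluation of $\langle\theta\rangle(x,y)\in\widetilde{D}$ equals $(v-u)\mu(\bar\theta)$. It vanishes by assumption. Thus $\bar\theta$ is a $\tau$-invariant element of $\ker\mu$, and so it is the image of some $\eta\in\Jc$ of total order $k$. Replacing $\eta$ by $\frac12(\eta+\tau\eta)$, we may assume that $\eta$ is $\tau$-invariant. Then $\theta-\eta$ satisfies the hypotheses of the proposition, and it is either zero or of total order less than $k$. Therefore $\theta-\eta\in\Jc$, and hence $\theta\in\Jc$.
\end{proof}

\subsection{Basis of identities}\label{sub32}

Proposition \ref{key} supplies the inductive step in the proof of our main theorem.

\begin{thm}\label{main}
Over a field of characteristic zero, every polynomial identity of the Witt algebra $W_1$ is a consequence of the standard identity \eqref{st5}.
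\end{thm}

\begin{proof}
Every identity is equivalent to the set of complete linearizations of its multihomogeneous components. Hence it suffices to consider a multilinear identity $\Phi$ of $W_1$. We use induction on its degree $n$. There are no nonzero identities of degree $1$, so let $n\geqslant 2$ and assume that all identities of $W_1$ of degree less than $n$ follow from \eqref{st5}.

Let $\widetilde{L}$ be the free algebra on the set $Z\cup\{x,y\}$ in the variety defined by \eqref{st5}. It is graded by the total degree in the variables of $Z$. Let $L$ be its quotient by the sum of the components of degree at least $n-1$.

We claim that $L$ is admissible. Through the natural homomorphism $\Ff\to L$ and the adjoint action, the enveloping algebra $\U(\Ff)$ acts on $L$. The kernel of the epimorphism $\U(\Ff)\to\Ec$ is graded; let $E$ be a homogeneous element of degree $d$ in this kernel. If $d\geqslant n-1$, then $E$ acts on $L$ as zero by the definition of $L$. If $d\leqslant n-2$, then the Lie polynomial $Ex$ is an identity of $W_1$ of degree $d+1<n$. By the induction hypothesis it is an identity of $L$, so $E$ again acts as zero. Thus the action factors through $\Ec$. The same two cases show that $\Ff\to L$ factors through $\Lf$, which proves the claim.

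Choose any two variables of $\Phi$ and rename them $x$ and $y$, taking the remaining $n-2$ variables from $Z$. We write $\Phi=\Phi(x,y)$. Up to sign, a Lie monomial which is linear in $x$ and in $y$ has the form $E_0[E_1x,E_2y]$ with $E_0,E_1,E_2\in\U(\Ff)$. By the Leibniz rule, $\Phi$ is therefore a sum of terms of the form $[E_1x,E_2y]$. Let $\eta\in\Ec\ot\Ec$ be the image of the sum of the corresponding tensors $E_1\ot E_2$. By \eqref{right}, the equality
$$
\Phi(x,y)-\Phi(y,x)=\langle\eta+\tau\eta\rangle(x,y)
$$
holds both in $\W(\widetilde{D})$ and in $L$. Its left-hand side is an identity of $W_1$, and hence of $\W(\widetilde{D})$. By Proposition \ref{key}, it vanishes in $L$. Since its degree in the variables of $Z$ is $n-2$, it vanishes in $\widetilde{L}$, i.e. it is a consequence of \eqref{st5}.

Thus, modulo the consequences of \eqref{st5}, the polynomial $\Phi$ is invariant under every transposition of its variables. It is therefore congruent to its average over the symmetric group $\mathfrak{S}_n$. This average is a scalar multiple of the complete linearization of the polynomial obtained from $\Phi$ by setting all its variables equal. The latter is a Lie polynomial of degree $n\geqslant 2$ in one variable, so it is zero. Hence $\Phi$ is a consequence of \eqref{st5}.
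\end{proof}

Molev \cite{Mol} proved that the multilinear component of degree $n$ of $\Lf$ is isomorphic, as an $\mathfrak{S}_n$-module, to the space of $\mathfrak{S}_n$-harmonic polynomials of degree $n-1$. Together with Theorem \ref{main}, this gives the following description.

\begin{kor}\label{free}
The free Lie algebra on $Z$ in the variety defined by \eqref{st5} is isomorphic to $\Lf\subset\W(D)$. The dimension of its multilinear component of degree $n$ equals the number of permutations in $\mathfrak{S}_n$ with $n-1$ inversions.
\end{kor}

\begin{rem}
By Lemma \ref{basic}, Theorem \ref{main} also holds for every $\W(A)$ which contains $W_1$. This includes the Witt algebra $\kk[t,t^{-1}]\frac{d}{dt}$ and, for $\kk=\mathbb{R}$, the Lie algebra of smooth vector fields on the line. Furthermore, by a theorem of Dzhumadil'daev and L\"ofwall \cite{DL}, the free Novikov algebra is generated by $Z$ inside $D$ with respect to the product $(a,b)\mapsto ab'$. Hence \eqref{st5} is also a basis of the Lie identities which are satisfied by the commutator in all Novikov algebras.
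\end{rem}

Next, consider the {\em identities of the natural representation} of $W_1$. These are the elements of the free associative algebra $\U(\Ff)$ which act as zero on $\kk[t]$ whenever the variables are replaced by vector fields. They form the kernel of the homomorphism $\rho\colon\U(\Ff)\to D[\partial]$ given by $z\mapsto z\partial$ for $z\in Z$.

\begin{thm}\label{weak}
The ideal $\ker\rho$ is generated by the elements $s_3(f,g,h)$ with $f,g,h\in\Ff$.
\end{thm}

\begin{proof}
Let $N$ be the two-sided ideal generated by these elements. The coefficients of the operator $s_3(f\partial,g\partial,h\partial)$ are alternating in $f,g,h$ and contain at most two derivatives. Hence they vanish, so that $N\subset\ker\rho$.

For $f_1,\ldots,f_5\in\Ff$ and $k=0,\ldots,4$ put
$$
m_k=\sum_{\sigma\in\mathfrak{S}_4}\sgn\sigma\,
f_{\sigma(1)}\ldots f_{\sigma(k)}\,f_5\,f_{\sigma(k+1)}\ldots f_{\sigma(4)} .
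$$
For $k\neq 2$ the element $m_k$ is alternating in three adjacent factors, so it belongs to $N$. The alternating sum of $s_3(f_1,f_2,f_5)f_3f_4$ over $f_1,\ldots,f_4$ equals $2(m_0-m_1+m_2)$, so $m_2\in N$ as well. The value of the left-hand side of \eqref{st5} at $f_1,\ldots,f_5$ is a linear combination of $m_0,\ldots,m_4$. Thus the Lie ideal $N\cap\Ff$ contains all consequences of \eqref{st5}.

By Theorem \ref{main}, the algebra $B=\U(\Ff)/N$ is therefore a quotient of $\U(\Lf)$. Equip it with the filtration induced by the standard filtration of $\U(\Lf)$. As $s_3(f,g,h)=\cyc[f,g]\,h$, the graded algebra $\gr B$ is a quotient of $\Pc$. The composition of the surjection $\Pc_k\to\gr_kB$ with the map which takes the coefficient of $\partial^k$ in the image under $\rho$ is $\pi_k$. By Proposition \ref{products}, $\rho$ induces an injective map on $\gr B$, and hence on $B$.
\end{proof}

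\subsection{Embedding problem}\label{sub33}

For a differential algebra $A$, the Lie algebra of special derivations $A\partial\subset\operatorname{Der}A$ is isomorphic to $\W(A/J)$, where $J$ is the differential ideal of all $a\in A$ such that $ab'=0$ for every $b\in A$. In particular, $D\partial\cong\W(D)$. Hence, by Corollary \ref{free}, the free algebras of the variety defined by \eqref{st5} embed into Lie algebras of special derivations. The next lemma gives an obstruction to the existence of such an embedding for other algebras of this variety.

\begin{lem}\label{obstr}
Let $L$ be a Lie algebra and let $f_i,g_i,h_i,e_i\in L$ be such that
$$
\sum_i p(f_i,g_i,h_i)\cdot e_i=0\quad\text{in }\Sy^3(L).
$$
Then every homomorphism $L\to\W(A)$ annihilates the element $\sum_iw(f_i,g_i,h_i)\,e_i$.
\end{lem}

\begin{proof}
The hypothesis is preserved by homomorphisms, so we may assume that $L=\W(A)$. Consider the linear map
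$$
\Sy^3(L)\to A,\qquad a\cdot b\cdot c\mapsto a''bc+ab''c+abc''.
$$
By Lemma \ref{basic}, it takes $p(f,g,h)\cdot e$ to
$$
e\cyc\left(f''[g,h]+f[g,h]''\right)+e''\cyc f[g,h]=2\Wr(f,g,h)\,e=-w(f,g,h)\,e,
$$
and the lemma follows.
\end{proof}

\begin{thm}\label{counter}
There exists a $9$-dimensional Lie algebra which satisfies all identities of $W_1$, but does not embed into $\W(A)$, and hence not into $A\partial$, for any differential algebra $A$.
\end{thm}

\begin{proof}
Let $M=\kk[a,b,c]/(a^3,b^2,c^2)$ with the derivation determined by
$$
a'=2a,\qquad b'=3b,\qquad c'=-c .
$$
Each of the twelve monomials $m\in M$ is an eigenvector of this derivation. Denoting its eigenvalue by $|m|$, in $\W(M)$ we have
\begin{equation}\label{monom}
[m_1,m_2]=(|m_2|-|m_1|)\,m_1m_2,\qquad
\Wr(m_1,m_2,m_3)=\prod_{i<j}(|m_j|-|m_i|)\;m_1m_2m_3 .
\end{equation}
Since $[a,a]=0$, the monomials other than $a^2$ span a subalgebra of $\W(M)$. Since $|bc|=|a|$ and $|a^2c|=|b|$, the monomials $bc$ and $a^2c$ span an ideal of this subalgebra. Let $L$ be the quotient. As a subquotient of $\W(M)$, it satisfies all identities of $W_1$. It has a basis $e_{-1},e_0,\ldots,e_7$ consisting of the classes of the monomials
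$$
c,\quad 1,\quad ac,\quad a,\quad b,\quad abc,\quad ab,\quad a^2bc,\quad a^2b,
$$
respectively, where the subscript is the eigenvalue.

In $L$ we have $[e_3,e_{-1}]=[e_2,e_1]=0$. Hence, by \eqref{monom}, in $\Sy^2(L)$ we get
\begin{align*}
p(e_2,e_3,e_{-1})&=3\,e_1\cdot e_3+e_{-1}\cdot e_5, &
p(e_0,e_2,e_{-1})&=3\,(e_{-1}\cdot e_2-e_0\cdot e_1),\\
p(e_0,e_2,e_3)&=e_0\cdot e_5-e_2\cdot e_3, &
p(e_0,e_2,e_1)&=e_1\cdot e_2 .
\end{align*}
These formulae imply the following equality in $\Sy^3(L)$:
$$
p(e_2,e_3,e_{-1})\cdot e_2-\tfrac13\,p(e_0,e_2,e_{-1})\cdot e_5
-p(e_0,e_2,e_3)\cdot e_1-4\,p(e_0,e_2,e_1)\cdot e_3=0 .
$$
On the other hand, computing in $\W(M)$ by means of \eqref{basic1} and \eqref{monom}, we find
\begin{align*}
&w(e_2,e_3,e_{-1})\,e_2-\tfrac13\,w(e_0,e_2,e_{-1})\,e_5
-w(e_0,e_2,e_3)\,e_1-4\,w(e_0,e_2,e_1)\,e_3\\
&\qquad=-2\,(12-2-6+8)\,e_6=-24\,e_6 .
\end{align*}
By Lemma \ref{obstr}, every homomorphism $L\to\W(A)$ annihilates $e_6$.
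\end{proof}

\end{document}
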